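# Soliton resolution without symmetry for the damped Klein–Gordon equation with a generic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution for the focusing damped Klein–Gordon equation in dimensions 2 and 3, for generic small perturbations of any subcritical power. The result holds for all global solutions and in the full limit $t\to\infty$, with no assumption of symmetry, boundedness or nondegeneracy. The solitons are fixed bound states moved by rigid motions, and the limiting energy alone determines them. For the pure power as well, in dimensions 2 to 5, we prove that every global solution is bounded and concentrates in a ball of radius $C\log t$, with the optimal constant $C$.

## 1. Introduction

Let $\alpha>0$, $2\le d\le5$ and $1<p<\frac{d+2}{d-2}$. We consider real solutions $\vec u=(u,u_t)\in H^1\times L^2$ of
$$u_{tt}+2\alpha u_t-\Delta u+u=f(u),\qquad f(u)=|u|^{p-1}u+g(u),\qquad x\in\mathbb R^d. \tag{1}$$
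Here $g$ lies in the Banach space $\mathcal X^1$ of odd $C^1$ functions with $g'(0)=0$ and finite norm $\|g'\|_\infty$. For the evolution problem we assume
$$\|g'\|_\infty<\tfrac{p-1}{p+3}. \tag{2}$$
Put $F(s)=\int_0^sf$ and $J(u)=\frac12\|u\|_{H^1}^2-\int F(u)$. The energy $E(t)=J(u)+\frac12\|u_t\|_2^2$ satisfies $E'=-2\alpha\|u_t\|_2^2$. We write $E_\infty$ for its limit.

A *bound state* is a nonzero $W\in H^1$ with $-\Delta W+W=f(W)$. Two bound states are *congruent* if $W'=\pm W\circ\theta$ for an isometry $\theta$ of $\mathbb R^d$. A *family* is a finite, possibly empty, list of bound states, with repetitions allowed. Its energy is $\sum J(W_j)$. Two families are *equivalent* if they agree up to order and congruence.

### Previous results

Soliton resolution asserts that each global solution is asymptotic to a sum of separating copies of the members of one fixed family. The best results known to me are the following.

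* Resolution holds for $d=1$ (Côte–Martel–Yuan [CMY]) and for radial solutions, which carry at most one soliton (Burq–Raugel–Schlag [BRS]).
* Without symmetry, Feireisl [F] and Li–Zhao [LZ] decompose *bounded* solutions along *subsequences* of times. The profiles and their number may depend on the subsequence. Boundedness was available only for $p\le d/(d-2)$; see [Ca, LZ, P].
* Côte–Yuan [CY] obtain full convergence for a single soliton, under conditions on the kernel of its linearization.
* Sums of two, three and four ground states are described in [CMYZ, I1, I2]; see [I3] for a recent account. Côte–Du [CD] construct symmetric and collinear multi-solitons.

A basic obstacle is that the set of nonradial bound states is not understood. It can contain elements with no symmetry at all, and its discreteness is only conjectural [AMPW]. A soliton might therefore keep changing shape, or split and recombine. For the energy-critical wave equation, resolution with fixed profiles is in fact false [CHS].

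### New results

Let $\mathcal X$ consist of the $g\in\mathcal X^1$ that are $C^\infty$ wherever the power is: on $\mathbb R$ if $p$ is an odd integer, and on $\mathbb R\setminus\{0\}$ otherwise. With the norm of $\mathcal X^1$ and local $C^\infty$ convergence on that set, $\mathcal X$ is a Fréchet space.

**Theorem 1 (soliton resolution).** *Let $d\in\{2,3\}$. There is a dense $G_\delta$ set $\mathcal R\subset\mathcal X$ with the following property. Let $g\in\mathcal R$ satisfy (2), let $\alpha>0$, and let $u$ be any solution of (1) that does not blow up in finite positive time. Then there are $N\ge0$, bound states $W_1,\dots,W_N$, and continuous paths $z_j(t)\in\mathbb R^d$, $O_j(t)\in SO(d)$ such that, as $t\to\infty$,*
$$\Big\|u(t)-\sum_{j=1}^NW_j\big(O_j(t)(\cdot-z_j(t))\big)\Big\|_{H^1}+\|u_t(t)\|_2\to0,\qquad |z_i(t)-z_j(t)|\to\infty\quad(i\ne j).$$
*The family $(W_j)$ is determined up to equivalence by the number $E_\infty$.*

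The main ingredient is an elliptic theorem.

**Theorem 2.** *Let $d\in\{2,3\}$. For all $g$ in a dense $G_\delta$ set $\mathcal R\subset\mathcal X$, any two families with the same energy are equivalent. In other words, the energies of pairwise noncongruent bound states are linearly independent over $\mathbb Q$.*

The third theorem needs no genericity and includes the pure power. Let $m>0$ be the infimum of the energies of the bound states.

**Theorem 3.** *Let $2\le d\le5$, let $g\in\mathcal X^1$ satisfy (2), and let $u$ be a forward global solution.*

*(a) $\vec u$ is bounded in $H^1\times L^2$, and $u_t\to0$ in $L^2$. Every sequence $t_n\to\infty$ has a subsequence along which*
$$u(t_n)-\sum_jW_j(\cdot-x_j^n)\to0\ \text{ in }H^1,\qquad |x_i^n-x_j^n|\to\infty\quad(i\neq j),$$
*for some family $(W_j)$ of energy $E_\infty$.*

*(b) If $E_\infty>0$ and $\lambda>\Lambda:=\frac12\big(\frac{E_\infty}{m}-1\big)$, then $\|u(t)\|_{H^1(|x|>\lambda\log t)}\to0$.*

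In (a), the main new point is boundedness in the whole subcritical range. Part (b) gives $|z_j(t)|\le(\Lambda+o(1))\log t$ in Theorem 1. The constant is optimal: for $g=0$ and $p>2$, the collinear $N$-solitons of [CD] have $E_\infty=Nm$, and their outer centers lie at distance $(\frac{N-1}2+o(1))\log t$ from the origin.

I do not prove that $0\in\mathcal R$, so resolution with fixed profiles for the exact power remains open. Nor do I prove that the rotations $O_j(t)$ converge. They can be omitted for radial profiles.

### Method

The perturbation $g$ is a function of one variable. To first order, its effect on the energy of a bound state depends only on the distribution function of that state. Accordingly, Sard's theorem shows only that families of equal energy are generically *equimeasurable*:
$$\sum_j\big|\{|W_j|>c\}\big|=\sum_j\big|\{|W'_j|>c\}\big|\qquad\text{for all }c>0.$$
The following rigidity theorem closes the gap.

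**Theorem 4.** *Let $d\in\{2,3\}$, $g\in\mathcal X^1$ and $k\ge2$. Suppose that $f$ is $C^k$ on $(0,\infty)$ but is not $C^{k+1}$ on any subinterval. Then equimeasurable families are equivalent.*

We view the level sets of $W$ as a Hamiltonian control system, with the level as time and $f$ as the control. Roughness of $f$ forces a whole Lie algebra of geometric integrals to agree for the two families. These integrals determine a piece of a level set, together with its Cauchy data. The use of iterated brackets is borrowed from nonlinear observability theory [HK]. A Baire argument then returns to smooth nonlinearities.

## 2. Proof of Theorem 3(a)

Let $p_*=\frac{d+2}{d-2}$ if $d\ge3$, and fix any $p_*>p$ if $d=2$. We use the standard local theory [BRS, §2], which the Lipschitz term $g$ does not affect. Data of norm at most $R$ give a solution on an interval of length $\tau(R)>0$, with
$$\|\vec u\|_{L^\infty(H^1\times L^2)}+\|u\|_{L^{p_*}L^{2p_*}}\le C(R).$$
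In particular $f(u)\in L^1_{loc}L^2$, which justifies the integral identities below. The linear damped flow decays exponentially in $H^1\times L^2$.

Put $I(u)=\langle J'(u),u\rangle$. With $G_0=\int_0^sg$ we have $|sg(s)-(p+1)G_0(s)|\le\frac{p+3}2\|g'\|_\infty s^2$. Hence, for some $\kappa\in(0,1]$ and every $\varepsilon>0$,
$$(p+1)J(u)-I(u)\ge\kappa\|u\|_{H^1}^2,\qquad |f(s)|\le\varepsilon|s|+C_\varepsilon|s|^p. \tag{3}$$
It follows that the norms and energies of bound states are bounded below by positive constants. Also
$$\Big(\frac d{dt}+2\alpha\Big)\langle u,u_t\rangle=\|u_t\|_2^2-I(u)\ge\frac{p+3}2\|u_t\|_2^2+\kappa\|u\|_{H^1}^2-(p+1)E(t). \tag{4}$$

**The energy is nonnegative.** This is Levine's concavity argument [Le]. Suppose, after a time shift, that $b=-2E(0)>0$. On $[0,T]$ set
$$\Theta(t)=\|u(t)\|_2^2+2\alpha\int_0^t\|u\|_2^2+2\alpha(T-t)\|u(0)\|_2^2+b(t+\sigma)^2 .$$
By (4), $\Theta''\ge(p+3)\big(\|u_t\|_2^2+2\alpha\int_0^t\|u_t\|_2^2+b\big)$. Cauchy–Schwarz gives $\Theta\Theta''\ge\frac{p+3}4\Theta'^2$. Thus $\Theta^{-(p-1)/4}$ is positive and concave, so $(p-1)T\Theta'(0)\le4\Theta(0)$. Choose $\sigma>0$ with $(p-1)\Theta'(0)>8\alpha\|u(0)\|_2^2$ and let $T\to\infty$ to get a contradiction. Hence $E\ge0$ and
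$$\int_0^\infty\|u_t\|_2^2\,dt<\infty. \tag{5}$$

**Boundedness.** Put $R^2=2((p+1)E(0)+1)/\kappa$ and $\tau=\tau(R)$. Take $\phi\in C_c^\infty(0,\tau)$ with $\int\phi^2=1$. Multiply (4) by $\phi(t-s)^2$, integrate by parts, and use Young's inequality:
$$\frac\kappa2\int\phi(t-s)^2\|\vec u(t)\|_{H^1\times L^2}^2\,dt\le(p+1)E(0)+C_\tau\int_s^{s+\tau}\|u_t\|_2^2\,dt .$$
By (5), every sufficiently late interval of length $\tau$ contains a time at which $\|\vec u\|_{H^1\times L^2}\le R$. The local theory then bounds $\vec u$ for all times.

**Asymptotic stationarity.** By (5), $u(\cdot+h)-u\to0$ in $L^1([t,t+1];L^2)$ as $t\to\infty$, uniformly in $h\in[0,1]$. Interpolation with the $L^{p_*}L^{2p_*}$ bound gives the same convergence in $L^pL^{2p}$. So $f(u(\cdot+h))-f(u)\to0$ in $L^1([t,t+1];L^2)$. Duhamel's formula and exponential decay yield
$$\sup_{0\le h\le1}\|\vec u(t+h)-\vec u(t)\|_{H^1\times L^2}\to0. \tag{6}$$
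With (5), this gives $u_t\to0$. Integrating (1) over $[t,t+1]$ then gives $J'(u(t))\to0$ in $H^{-1}$.

**Decomposition.** Successively extract nonzero weak limits $W_j$ of mutually diverging translates $u(t_n,\cdot+x_j^n)$. They are bound states, and $\sum\|W_j\|_{H^1}^2\le\sup_t\|u\|_{H^1}^2$, so the process stops. All translates of the remainder $r_n$ then tend weakly to zero. By Lions' vanishing lemma [Li, Lemma I.1], $r_n\to0$ in $L^{p+1}$. Testing $J'(u(t_n))$ against $r_n$ and using (3),
$$\|r_n\|_{H^1}^2=\int f(u(t_n))r_n+o(1)\to0 .$$
In particular $\sum J(W_j)=E_\infty$. ∎

## 3. Proof of Theorem 4

By elliptic regularity and comparison, bound states are $C^2$ and are $O(e^{-|x|/2})$. Under the present hypotheses they are $C^{3,\beta}$, for all $\beta<1$, where they do not vanish.

Let $(W_j)$ and $(W_j')$ be nonempty equimeasurable families. It suffices to find one congruent pair, since we can then remove it and argue by induction.

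### 3.1. A Poisson bracket

A *datum* $\mathsf D=(\Sigma,\pi)$ consists of a closed smooth immersed hypersurface $\Sigma$ in $\mathbb R^d$, possibly disconnected, with a unit normal $\nu$, and a smooth function $\pi:\Sigma\to(0,\infty)$. Let $\gamma$ be the metric and $A=\nabla\nu$ the second fundamental form. On a datum, $\nabla$, $\Delta$ and integrals are intrinsic. Put
$$H=\operatorname{tr}A,\qquad K=\tfrac12(H^2-|A|^2),\qquad T=H\gamma-A,\qquad B=\Delta H .$$
For curves, $K$ and $T$ vanish.

Consider a variation with normal velocity $v$, and let a dot denote differentiation along normal trajectories. The standard formulas for curves and surfaces are
$$\dot\gamma=2vA,\qquad (d\Sigma)^{\textstyle\cdot}=Hv\,d\Sigma,\qquad \dot H=-\Delta v-|A|^2v,\qquad \dot K=-\operatorname{div}(T\nabla v)-HKv. \tag{7}$$
They imply
$$\dot B=-\Delta^2v-|A|^2\Delta v+(\text{terms of order at most one in }v). \tag{8}$$

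A *density* is a finite sum of terms of the form $\Phi(\pi)$ times a complete contraction of a product of tensors $\nabla^iA$ and $\nabla^j\pi$, where $\Phi\in C^\infty(0,\infty)$. Let $\mathcal F$ be the space of functionals $P=\int_\Sigma a$, with $a$ a density. Integration by parts gives unique densities $P_\Sigma,P_\pi$ such that
$$\dot P=\int(P_\Sigma v+P_\pi\dot\pi).$$
Define elements of $\mathcal F$ by
$$\{P,Q\}=\int(P_\Sigma Q_\pi-P_\pi Q_\Sigma),\qquad \partial P=\int P_\pi .$$
Thus $\{P,Q\}$ is the derivative of $P$ in the direction
$$X_Q:\qquad v=Q_\pi,\qquad \dot\pi=-Q_\Sigma .$$
For $Q=\int\Phi(\pi)$, this direction is $v=\Phi'(\pi)$, $\dot\pi=-H\Phi(\pi)$.

**Lemma 5.** *The bracket satisfies the Jacobi identity, and $\partial$ is a derivation of it.*

*Proof.* Write hypersurfaces near $\Sigma_0$ as $y+h(y)\nu_0(y)$, and use $\zeta=\int_0^h\det(1+sA_0)\,ds$ as the coordinate in place of $h$. Then $v\,d\Sigma=\zeta_t\,d\Sigma_0$. Also $\dot\pi=\pi_t-\chi v$, where $\chi$ accounts for tangential motion and depends only on the datum. The variational derivatives relative to $d\Sigma_0$ are therefore
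$$\frac{\delta P}{\delta\zeta}=P_\Sigma-\chi P_\pi,\qquad \frac{\delta P}{\delta\pi}=P_\pi\frac{d\Sigma}{d\Sigma_0}.$$
The terms containing $\chi$ cancel in the bracket, so
$$\{P,Q\}=\int\Big(\frac{\delta P}{\delta\zeta}\frac{\delta Q}{\delta\pi}-\frac{\delta P}{\delta\pi}\frac{\delta Q}{\delta\zeta}\Big)d\Sigma_0 .$$
This is the canonical bracket, which satisfies the Jacobi identity by symmetry of second variations. It is invariant under adding a constant to $\pi$, so $\partial$ is a derivation. ∎

### 3.2. The evolution of level sets

By Sard's theorem and decay at infinity, there is an open interval $\mathcal I\subset(0,\max_j\|W_j\|_\infty)$ of regular values of all the $|W_j|$ and $|W'_j|$. For $c\in\mathcal I$, let $\mathsf D(c)$ be the disjoint union of the sets $\{|W_j|=c\}$, with
$$\nu=-\nabla|W_j|/|\nabla W_j|,\qquad \pi=\tfrac12|\nabla W_j|^2 ,$$
where the gradients are Euclidean. Define $\mathsf D'(c)$ in the same way. We call all these data the *levels*.

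**Lemma 6.** *The levels are smooth. For $P\in\mathcal F$, the function $c\mapsto P(\mathsf D(c))$ is $C^1$. With $Q_0=\int\sqrt{2\pi}$,*
$$-\frac d{dc}P(\mathsf D(c))=\{P,Q_0\}(\mathsf D(c))+(f(c)-c)\,\partial P(\mathsf D(c)). \tag{9}$$
*The same holds for $\mathsf D'$.*

*Proof.* Smoothness of level sets for nonsmooth $f$ is known [N]. We obtain the version we need from the partial hodograph transform [KN]. Locally, write $\{|W_j|=c\}$ as $x_d=\psi(x',c)$. Then $\psi\in C^{3,\beta}$ solves
$$\sum a^{ik}(D\psi)\,\partial_{ik}\psi=f(c)-c$$
in the variables $(x',c)$, where the matrix $(a^{ik})$ is smooth and definite.

The right side does not depend on $x'$. Take difference quotients in $x'$ and apply interior Schauder estimates. By induction, every $x'$-derivative of $\psi$ lies in $C^{2,\beta}_{loc}$. Since $\pi=(1+|\nabla_{x'}\psi|^2)/(2\psi_c^2)$, the datum is a $C^1$ function of $c$ with values in $C^\infty$.

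As $c$ decreases, the normal velocity is $v=1/q$, where $q=|\nabla W_j|=\sqrt{2\pi}$. The elliptic equation reads $\partial_\nu q+Hq=f(c)-c$. So $\dot\pi=-Hq+f(c)-c$, which is (9). ∎

### 3.3. The use of roughness

Let $\mathfrak L\subset\mathcal F$ be the Lie algebra generated by the functionals $\int\Phi(\pi)$. For either sign, put
$$[P]_\pm(c)=P(\mathsf D(c))\pm P(\mathsf D'(c)),\qquad \mathcal N_\pm=\{P\in\mathcal F:\ [P]_\pm\equiv0\text{ on }\mathcal I\}.$$

**Lemma 7.** *We have $\{\mathcal N_\pm,\mathfrak L\}\subset\mathcal N_\pm$ and $\mathfrak L\subset\mathcal N_-$.*

*Proof.* Fix a sign and omit it. By (9) and induction, every function $[P]$ is $C^{k+1}$. If $P\in\mathcal N$, then
$$[\{P,Q_0\}](c)+(f(c)-c)\,[\partial P](c)=0 .$$
Near a point where $[\partial P]\ne0$, this would make $f$ of class $C^{k+1}$, contrary to hypothesis. Hence both $\partial P$ and $\{P,Q_0\}$ lie in $\mathcal N$.

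Let $\mathfrak S=\{Q\in\mathcal F:\{\mathcal N,Q\}\subset\mathcal N\}$. It contains $Q_0$, and it is a Lie algebra by the Jacobi identity. It is stable under $\partial$, because $\{P,\partial Q\}=\partial\{P,Q\}-\{\partial P,Q\}$. So it contains $\int\pi^{1/2-j}$ for all $j\ge0$. These powers span a dense subspace of $C^1$ on every compact subinterval of $(0,\infty)$. Passing to the limit at each fixed $c$ shows that $\mathfrak S$ contains every $\int\Phi(\pi)$. Thus $\mathfrak L\subset\mathfrak S$.

By equimeasurability and the coarea formula, $\int\pi^{-1/2}\in\mathcal N_-$. Applying $\partial$ repeatedly and using density again, every $\int\Phi(\pi)$ lies in $\mathcal N_-$. The first assertion now gives $\mathfrak L\subset\mathcal N_-$. ∎

**Corollary 8.** *Let $\omega=da$ or $\omega=da\wedge db$, where $a,b$ are densities. If $\omega$ vanishes on all levels, then so does its variation $X_Q\omega$, for every $Q\in\mathfrak L$.*

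*Proof.* The functional $P=\int|\omega|^2$ lies in $\mathcal N_+$, hence so does $\{\{P,Q\},Q\}$. On a datum where $\omega\equiv0$, the latter equals $2\int|X_Q\omega|^2$. ∎

### 3.4. Pointwise invariants

Let $\mathcal A$ be the unital algebra generated by the densities $Q_\Sigma$, where $Q\in\mathfrak L$ does not depend on $\pi$. For such $Q$, and for $a$ independent of $\pi$,
$$\Big\{\int\Phi(\pi)a,\;Q\Big\}=-\int\Phi'(\pi)\,a\,Q_\Sigma .$$
Induction on the number of factors gives
$$\int\Phi(\pi)a\in\mathfrak L\qquad\text{for all }\Phi\text{ and all }a\in\mathcal A. \tag{10}$$
In particular, $\mathcal A$ is stable under $a\mapsto(\int a)_\Sigma$. By (7),
$$\Big(\int1\Big)_\Sigma=H,\qquad \Big(\int H\Big)_\Sigma=2K,\qquad \Big(\int H^2\Big)_\Sigma=-2B-2H|A|^2+H^3 .$$
So $H,K,B\in\mathcal A$.

For $\xi\in\mathbb R^3$, put $z=\xi_1H+\xi_2K+\xi_3B$ and $S(\xi)=e^{-z}(\int e^z)_\Sigma$. As a power series in $\xi$, $S$ has coefficients in $\mathcal A$. By (7), (8) and integration by parts, it is a polynomial:
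$$S(\xi)=-\xi_3\,e^{-z}\Delta^2e^z-(\xi_1+\xi_3|A|^2)|\nabla z|^2-\xi_2\,T(\nabla z,\nabla z)+S_2(\xi),\qquad\deg S_2\le2. \tag{11}$$
Its part of degree five is $-\xi_3|\nabla z|^4$. The coefficients of $\xi_1^3$ and $\xi_1^2\xi_2$ are
$$-|\nabla H|^2\qquad\text{and}\qquad-2\nabla H\cdot\nabla K-T(\nabla H,\nabla H). \tag{12}$$

Let $Y$ be the vector consisting of $\pi,H,K,B$ and all coefficients of $S$. Fix $c$, and let $\Sigma,\Sigma'$ be the hypersurfaces of $\mathsf D(c),\mathsf D'(c)$. By (10) and Lemma 7, every polynomial in $Y$ has the same integral over $\Sigma$ and $\Sigma'$. The images of the two area measures under $Y$ therefore coincide. So do their supports:
$$Y(\Sigma)=Y(\Sigma'). \tag{13}$$

**Lemma 9.** *Let $Z=H$ or $Z=(H,B)$. Suppose that $Z$ is a submersion at some point of $\Sigma\sqcup\Sigma'$, and that $Y$ is locally constant along the regular fibres of $Z$. Then there are a ball $U$ of regular values, and components $V\subset\Sigma$ and $V'\subset\Sigma'$ of $Z^{-1}(U)$, on which $Y$ is the same smooth function of $Z$.*

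*Proof.* By Sard's theorem and compactness, the common range of $Z$ contains a ball $U$ of regular values over which $Z$ is a trivial fibration. Its preimage has finitely many components, and on each of them $Y$ is a smooth function of $Z$. Fix one component in $\Sigma$. By (13), at each point of $U$ its function agrees with that of some component in $\Sigma'$. Thus $U$ is a finite union of relatively closed coincidence sets. One of them has an interior point, and we shrink $U$ accordingly. ∎

### 3.5. Local congruence

We claim that, for some $c$, there is a diffeomorphism between open pieces of $\mathsf D(c)$ and $\mathsf D'(c)$ preserving $\gamma$, $A$ and $\pi$.

**Case 1: $dH\wedge dB\not\equiv0$ on some level.** Then $d=3$. Lemma 9 with $Z=(H,B)$ gives a diffeomorphism $V\to V'$ preserving $Y$. It preserves $z$ for every $\xi$, and by the part of degree five in (11) it preserves $|\nabla z|^2$. Since $dH,dB$ span the cotangent space, it is an isometry.

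It therefore also preserves $e^{-z}\Delta^2e^z$, as well as $|A|^2=H^2-2K$. The cubic part of (11) now shows that it preserves $T(\nabla z,\nabla z)$ for all $\xi$. So it preserves $T$, and hence $A$.

**Case 2: $dH\wedge dB\equiv0$ on all levels, but $dH\not\equiv0$ on some level.** Apply Corollary 8 with $Q=\int e^{\lambda\pi}$, for which $v=\lambda e^{\lambda\pi}$. By (7) and (8), $e^{-\lambda\pi}X_Q(dH\wedge dB)$ is a polynomial in $\lambda$ whose $\lambda^6$ coefficient is $-|\nabla\pi|^4\,dH\wedge d\pi$. Hence $dH\wedge d\pi=0$ on all levels.

Apply Corollary 8 to this identity, now with $Q\in\mathfrak L$ independent of $\pi$. Then $v=0$ and $\dot\pi=-Q_\Sigma$, so $dH\wedge dQ_\Sigma=0$. Consequently $dH\wedge dY=0$, and Lemma 9 applies with $Z=H$.

By (12), the quantities $\pi$, $K$, $\Delta H$, $|\nabla H|^2$ and $T(\nabla H,\nabla H)$ are the same functions of $H$ on $V$ and $V'$. Define $s=s(H)$ by $ds=dH/|\nabla H|$. For curves, $s$ is arclength and the claim follows.

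For surfaces, parametrize an arc of $\{s=s_0\}$ by arclength $\theta$, and extend $\theta$ along the flow of $\nabla s$. Then
$$\gamma=ds^2+\rho^2d\theta^2,\qquad \partial_s\log\rho=\Delta s,\qquad\rho(s_0,\cdot)=1 .$$
Since $\Delta s$ is the same function of $s$ on both pieces, the metrics agree. In the associated orthonormal frame, the quantities
$$A_{11}=H-T(\nabla s,\nabla s),\qquad A_{22}=H-A_{11},\qquad A_{12}^2=A_{11}A_{22}-K$$
are also the same functions of $s$. If $A_{12}\not\equiv0$, restrict to an interval of $s$ where it does not vanish, and reverse $\theta$ on one piece if necessary. The second fundamental forms then agree.

**Case 3: $dH\equiv0$ on all levels.** For $Q=\int e^{\lambda\pi}$, the $\lambda^4$ coefficient of $e^{-\lambda\pi}X_Q(dH)$ is $-|\nabla\pi|^2d\pi$. So $d\pi=0$ on all levels. Corollary 8 with $Q=\int H$ then gives $dK=0$. All components are therefore circles or round spheres, with $\pi$ constant. By (13), one component from each family has the same values of $H$ and $\pi$. This proves the claim.

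### 3.6. Conclusion

By the uniqueness part of the fundamental theorem of curves and surfaces, the diffeomorphism is locally the restriction of an isometry of $\mathbb R^d$ matching the normals. After applying this isometry and a sign, some $W_i$ and $W'_j$ have the same value and gradient on a piece of a smooth hypersurface.

Their difference $w$ satisfies $|\Delta w|\le C|w|$. In a small ball, replace $w$ by zero on one side of the hypersurface. The resulting $H^2$ function satisfies the same inequality. By unique continuation [A], a solution of this inequality on a connected open set vanishes identically if it vanishes on an open subset. Applying this in the ball and then in $\mathbb R^d$ gives $W_i=W_j'$. ∎

## 4. Proof of Theorem 2

**Lemma 10.** *Suppose $f\in C^\infty(\mathbb R)$, and let $G\in C_c^\infty(\mathbb R\setminus\{0\})$ be even. For almost every $t$, any two families of equal energy for $f+tG'$ have the same value of $\sum_j\int G(W_j)$.*

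*Proof.* Fix the two cardinalities. Combine the two families into a tuple $\mathbf V=(V_j)$, with signs $\epsilon_j=1$ for the first and $\epsilon_j=-1$ for the second. Since $H^2\subset L^\infty$, the functional
$$\mathcal E(\mathbf V,t)=\sum_j\epsilon_j\Big(J(V_j)-t\int G(V_j)\Big)$$
is smooth for $V_j\in H^2$. Each exceptional $t$ comes from a point where
$$\mathcal E=0,\qquad D_{\mathbf V}\mathcal E=0,\qquad\partial_t\mathcal E\ne0. \tag{14}$$

At such a point the linearized operators are self-adjoint and Fredholm from $H^2$ to $L^2$. Lyapunov–Schmidt reduction gives a smooth map $\mathbf V(a,t)$, with $a$ in a finite-dimensional ball, such that all nearby critical points of $\mathcal E(\cdot,t)$ are of this form.

Put $e(a,t)=\mathcal E(\mathbf V(a,t),t)$. At points satisfying (14), $D_ae=0$ and $\partial_te\ne0$. So $\{e=0\}$ is locally a smooth graph $t=\tau(a)$, and nearby points satisfying (14) give critical values of $\tau$. By Sard's theorem these values form a null set. Countably many neighborhoods and cardinalities suffice. ∎

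Call a family *$n$-bounded* if it has at most $n$ members, each satisfying $|W|\le ne^{-|x|/2}$ and $\|W\|_\infty\ge1/n$. Every family is $n$-bounded for large $n$. We have the following compactness property.

**(C)** If $g_i\to g$ in $\mathcal X^1$, any sequence of $n$-bounded families for $g_i$ has a subsequence converging in $H^2$ to an $n$-bounded family for $g$, and the energies converge.

Indeed, local elliptic estimates and the uniform decay give convergence in $L^2\cap L^\infty$. The equation then gives convergence in $H^2$.

For two families of the same cardinality, let $\operatorname{dist}$ be the infimum of $\sum\|W_j-W_j'\|_{H^1}$ over reorderings and congruences. For different cardinalities, let it be $1$. This function is continuous. It vanishes only on equivalent families, since diverging translates tend weakly to zero.

Let $\mathcal B_n\subset\mathcal X^1$ be the set of $g$ admitting two $n$-bounded families of equal energy with $\operatorname{dist}\ge1/n$. By (C), $\mathcal B_n$ is closed. The conclusion of Theorem 2 holds on
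$$\mathcal R=\mathcal X\setminus\bigcup_n\mathcal B_n .$$
By Baire's theorem, it remains to approximate each $g\in\mathcal X$ by elements of $\mathcal X\setminus\mathcal B_n$, for fixed $n$.

We may assume $f\in C^\infty(\mathbb R)$. Indeed, if $p$ is not an odd integer, replace $f$ by $(1-\chi(\cdot/\varepsilon))f$, where $\chi$ is an even cutoff equal to one near zero. This perturbation tends to zero in $\mathcal X$, because $f(0)=f'(0)=0$.

Fix $k\ge2$. Let $\mathcal D$ be the space of odd functions in $C_c^\infty(\mathbb R\setminus\{0\})$, and let $\mathcal Y_k$ be its closure in $C_b^k(\mathbb R)$. We claim that a residual set of $h\in\mathcal Y_k$ has both of the following properties.

1. $f+h$ is not $C^{k+1}$ on any subinterval of $(0,\infty)$.
2. Families of equal energy for $f+h$ are equimeasurable.

For the first, fix a rational interval and an integer $l$. The set of $h$ for which $h^{(k)}$ is $l$-Lipschitz on that interval is closed and has empty interior.

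For the second, fix $G$ as in Lemma 10 and an integer $l$. Consider the set of $h$ admitting two $l$-bounded families of equal energy whose sums $\sum\int G(W_j)$ differ by at least $1/l$. It is closed by (C). It has empty interior, by Lemma 10 applied to $f+h$ for $h\in\mathcal D$. Countably many functions $G$ determine a Radon measure on $(0,\infty)$, so the claim follows.

By Theorem 4, every $h$ with these two properties satisfies $g+h\notin\mathcal B_n$. Thus $\{h\in\mathcal Y_k:g+h\notin\mathcal B_n\}$ is dense. It is also open, so it contains elements of $\mathcal D$ of arbitrarily small $C^k$ norm. Since $k$ is arbitrary, $g$ lies in the closure of $\mathcal X\setminus\mathcal B_n$ in $\mathcal X$. ∎

## 5. Proof of Theorem 1

All the families arising in Theorem 3(a) have energy $E_\infty$. By Theorem 2 they are equivalent to one family $(W_1,\dots,W_N)$. Hence, along the full sequence of integers $n$, there are functions $V_j^n=\pm W_j(O_j^n(\cdot-x_j^n))$, with $O_j^n\in O(d)$, such that
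$$\Big\|u(n)-\sum_jV_j^n\Big\|_{H^1}\to0,\qquad|x_i^n-x_j^n|\to\infty\quad(i\ne j).$$
By (6), $\sum_jV_j^{n+1}-\sum_jV_j^n\to0$ in $H^1$.

The centered profiles range over a compact subset of $H^1\setminus\{0\}$. Center at $x_j^n$ and take weak limits along subsequences. Exactly one of the points $x_i^{n+1}$ stays at bounded distance, and the two corresponding profiles have the same strong limit. After relabeling successively in $n$, we therefore have $\|V_j^{n+1}-V_j^n\|_{H^1}\to0$.

The $V_j^n$ lie in finitely many orbits of the group $SE(d)$ of orientation-preserving isometries, and distinct orbits are at positive distance. So each sequence $(V_j^n)_n$ eventually stays in one orbit. Replace $W_j$ by an element of that orbit.

If $\theta_n\in SE(d)$ and $\theta_n\cdot W_j\to W_j$, then $(\theta_n)$ is bounded and its limit points fix $W_j$. We can therefore choose inductively $\theta_j^n\in SE(d)$ with
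$$V_j^n=\theta_j^n\cdot W_j,\qquad(\theta_j^n)^{-1}\theta_j^{n+1}\to\mathrm{id}.$$
Join consecutive elements by short paths in a left-invariant metric. By (6), the resulting paths give the required decomposition for all real $t\to\infty$. ∎

## 6. Proof of Theorem 3(b)

Write $M=E_\infty$ and $\mathsf e=\frac12(u_t^2+|\nabla u|^2+u^2)-F(u)$. The idea is that the first moment of the energy beyond a hyperplane can grow appreciably only while some soliton is within about $\frac12\log t$ of that hyperplane.

**Step 1: point masses.** For every $\eta>0$ there are $T_\eta,r_\eta$ with the following property. For each $t\ge T_\eta$ there are points $z_j(t)$ and masses $m_j(t)\ge m$, of sum $M$, such that
$$\|u(t)\|_{H^1(\mathbb R^d\setminus\bigcup_jB(z_j,r_\eta))}\le\eta,\qquad \Big|\int\varphi\,\mathsf e-\sum_jm_j\varphi(z_j)\Big|\le\eta\|\varphi\|_\infty+r_\eta\|\nabla\varphi\|_\infty \tag{15}$$
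for all bounded Lipschitz $\varphi$.

Otherwise (15) would fail with $r_\eta=n$ at times $t_n\to\infty$. This contradicts part (a), by which, along a subsequence, $\mathsf e(t_n)$ is asymptotic in $L^1$ to the sum of the translated energy densities of the profiles. We need no continuity in $t$ of the points, the masses or their number.

For small $\eta$, the points $z_j(t)$ are bounded on bounded time intervals. Indeed, on such an interval $\mathsf e(t)$ ranges over a compact subset of $L^1$, while (15) places mass at least $m/2$ of $|\mathsf e|$ within a fixed distance of each $z_j(t)$.

**Step 2: flux through a gap.** For smooth bounded $\varphi(x_1)$ with bounded derivatives, the local energy and momentum identities give
$$\frac d{dt}\int\Big(\varphi\,\mathsf e-\frac{\varphi'}{2\alpha}u_t\,\partial_1u\Big)=-2\alpha\int\varphi u_t^2+\frac1{2\alpha}\int\varphi''\big(u_t^2+(\partial_1u)^2-\mathsf e\big). \tag{16}$$

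Fix $\mu\in(0,1)$. Let $\eta$ be small and $\ell$ large, depending on $\mu$. We claim that if $\|u(t)\|_{H^1(|x_1-a|<\ell)}\le\eta$ on $[t_1,t_2]$, then
$$\int_{t_1}^{t_2}\!\!\int_{|x_1-a|<1}\big(u_t^2+|\nabla u|^2+|\mathsf e|\big)\le C+C(t_2-t_1)e^{-2\mu\ell}. \tag{17}$$

To see this, put $w=(e^{-\mu|x_1-a|}-e^{-\mu\ell})_+$ and multiply (1) by $w^2u$:
$$\frac d{dt}\int w^2(uu_t+\alpha u^2)+\|wu\|_{H^1}^2=\int\big(w^2u_t^2+w'^2u^2+w^2uf(u)\big).$$
Since $\mu^2<\mu$, we have $w'^2\le\mu w^2+Ce^{-2\mu\ell}$. By (3), Hölder's inequality and the Sobolev inequality on the slab,
$$\int w^2uf(u)\le(\varepsilon+C_\varepsilon\eta^{p-1})\|wu\|_{H^1}^2 .$$
Absorb these multiples of $\|wu\|_{H^1}^2$ on the left, integrate in time, and use (5) and boundedness. This bounds $\int_{t_1}^{t_2}\|wu\|_{H^1}^2$ by the right side of (17). As $w$ is bounded below on $|x_1-a|<1$, (17) follows.

**Step 3: a barrier.** Fix $\lambda>\lambda'>\Lambda$ and put $\mu=\sqrt{\lambda'/\lambda}$. Let $\eta$ be small, and set
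$$D=D(T)=\sup\{|z_j(t)|:T_\eta\le t\le T\}.$$
We claim that $D<\lambda\log T$ for all large $T$. By (15) this proves (b), since $\lambda>\Lambda$ is arbitrary and $\eta$ can be arbitrarily small.

Suppose instead that $D\ge\lambda\log T$ for arbitrarily large $T$. Below, constants are independent of $\eta$, of $T$ and of the direction chosen as the $x_1$-axis, and $T$ is large depending on $\eta$. Put
$$R=D/\lambda',\qquad\ell=\mu R/2,\qquad b=MR/(2m),\qquad L=\max(b,D).$$
Then $Te^{-2\mu\ell}\le1$. Define
$$U(t,a)=\sum_jm_j(t)\,(z_{j,1}(t)-a)_+,\qquad \Pi(a)=\begin{cases}-Ma,&a\le-b,\\[2pt] \frac m{2R}(b-a)^2,&|a|\le b,\\[2pt] 0,&a\ge b.\end{cases}$$
The function $\Pi$ is $C^1$, with $0\le\Pi''\le m/R$ and $\Pi(a)\ge M(-a)_+$. In particular $U(T_\eta,\cdot)\le\Pi+\eta R$. For $t\in[T_\eta,T]$, the function $U(t,\cdot)-\Pi$ is constant on each of the half-lines $a\le-L$ and $a\ge L$.

For $|a|\le L$, let $\varphi_a\ge0$ be $\min\{(x_1-a)_+,\,L+R-a\}$, mollified at unit scale. Let $\mathcal U(t,a)$ be the integral on the left of (16) with $\varphi=\varphi_a$. It is continuous, and by (15),
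$$|\mathcal U-U|\le C_1\eta R\qquad\text{on }[T_\eta,T]\times[-L,L].$$
Let $\beta$ be the maximum of $\mathcal U-\Pi$ on this rectangle, attained at $(t_*,a_*)$. We show that
$$\beta\le(C_1+2)\eta R. \tag{18}$$

If not, there is $t_1\in(T_\eta,t_*)$ such that $\mathcal U(t,a_*)-\Pi(a_*)\ge\beta-\eta R$ on $[t_1,t_*]$, with equality at $t_1$. For $t$ in this interval, the function $V=U(t,\cdot)-\Pi$ satisfies
$$V(a_*)\ge\sup_{\mathbb R}V-(2C_1+1)\eta R .$$
Suppose that $z_{j,1}(t)=a_*+\rho$ with $0\le\rho\le R$. The function $V(a)-m(z_{j,1}-a)_++\frac m{2R}a^2$ is convex. Its convexity inequality at the three points $a_*-\sqrt\eta R$, $a_*$ and $a_*+R$ gives
$$\frac{\sqrt\eta}{1+\sqrt\eta}\,m(R-\rho)-\frac m2\sqrt\eta\,R\le(2C_1+1)\eta R .$$
Hence $\rho\ge(\frac12-C\sqrt\eta)R\ge\ell+r_\eta$. The same argument applies to points on the left of $a_*$.

So throughout $[t_1,t_*]$, all the points $z_j(t)$ are at distance at least $\ell+r_\eta$ from both hyperplanes $x_1=a_*$ and $x_1=L+R$. The function $\varphi_{a_*}''$ is bounded and supported within distance one of these hyperplanes. By (15), (16) and (17),
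$$\eta R=\mathcal U(t_*,a_*)-\mathcal U(t_1,a_*)\le C .$$
This is false for large $T$, which proves (18).

It follows that $U\le\Pi+C\eta R$ on $[T_\eta,T]\times\mathbb R$. Evaluate at $a=b-R$, where $\Pi=mR/2$:
$$z_{j,1}(t)\le b-\tfrac R2+C\eta R=(\Lambda+C\eta)R .$$
The direction of the $x_1$-axis was arbitrary, so $\lambda'R=D\le(\Lambda+C\eta)R$. For small $\eta$ this contradicts $\lambda'>\Lambda$. ∎
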